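\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}
\begin{document}
\title{A slope inequality for abelian varieties\\ and the canonical model of $A_{10}$}
\author{Claude}
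\date{Autonomous unpublished manuscript}
\maketitle

We work over $\C$. Write $\sA_g^P$ for the perfect cone compactification of the stack of principally polarized abelian $g$-folds and $A_g^P$ for its coarse space. It carries the Hodge bundle $\E$, the class $M=\det\E$ and the boundary $D$. Let $\Pi$ be the closure of the locus $\sA_1\times\sA_{g-1}$ of products. For a smooth complete curve $C$ mapping to $\sA_g^P$, put $\lambda=M.C$ and $\delta=D.C$.

Shepherd-Barron \cite{SB1}, following Weissauer \cite{We} and Hulek and Sankaran \cite{HS}, proved that $\delta\le12\lambda$. Equality is attained in $\Pi$, which is the exceptional locus of $12M-D$ \cite{SB2}. Since $K=(g+1)M-D$ and $A_g^P$ is terminal for $g\ge6$ \cite{ASB}, this gives the canonical model of $A_g$ when $g\ge11$. Finding it in lower genus is Open Problem 2 of \cite{G}. The case $g=6$ was recently settled by Wang \cite{Wa}.

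This paper has two aims. The first is an analogue for abelian varieties of the inequality $\delta\le(8+4/g)\lambda$ of Cornalba--Harris \cite{CH} and Xiao \cite{X} for curves. We show (Theorem \ref{slope}) that a family of abelian $g$-folds, $g\ge2$, whose generic member is indecomposable satisfies
$$\delta\le\Big(9+\frac6{g+1}\Big)\lambda,$$
and that every family whose generic member has no principally polarized elliptic factor satisfies
$$\delta\le10\lambda.$$
The constant $10$ is best possible. Both inequalities come with an extra term that counts intersections with $\Pi$.

The second aim is to find the canonical model of $A_{10}$ (Theorem \ref{canonical}). It is the flip of $A_{10}^P$ along $\Pi$, and we construct it by an explicit blow-up and blow-down. The products $B_1\times B_9$ are replaced by extensions of $B_9$ by the additive group, much as elliptic tails are replaced by cusps in the moduli of curves \cite{HH}. We do not determine the canonical models for $g=7,8,9$.

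The slope inequality rests on a bound for the singularities of theta divisors, proved in Section 2. That section builds on work of Ran \cite{R} and Pareschi--Popa \cite{PP}, and on the use of the evenness of $|2\Theta|$ by Musta\c t\u a--Popa \cite{MuP} and Schnell--Yang \cite{SY}. Its subject is also that of the recent preprints \cite{Ch}, \cite{HJ} and \cite{MeP}. We use nothing from these three and claim no priority over them for the results of that section.

\section{The locus of products}

We first recall how $\delta$ is computed. Call a real quadratic form $T$ on $\Z^g$ \emph{admissible} if $T\ge1$ on non-zero vectors. Suppose that $C\not\subset D$ and that $t$ is a local co-ordinate at $p\in C$. The period matrix is $\tau=Q\log t/2\pi i+\tau_0(t)$, with $\tau_0$ holomorphic, and the contribution of $p$ to $\delta$ is
\begin{equation}\label{delta}
\delta_p=\min_{T\ \rm admissible}\langle T,Q\rangle=\max\Big\{\sum a_v:\ Q=\sum a_vv^2\Big\},
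\end{equation}
where $a_v\ge0$ and the $v\in\Z^g$ are primitive. An orthogonal sum of admissible forms is admissible. So $\delta_p$ is additive on direct sums, and the perfect cone of a direct sum is the sum of the cones of the summands.

A branch of $\Pi$ through a point $x\in\sA_g^P$ is given by a unimodular sublattice of rank $2$ that splits off from the cone and from the limit mixed Hodge structure of $x$. The projectors onto two such sublattices commute on the graded pieces, because polarized abelian varieties and positive definite lattices decompose uniquely. By strictness they commute. So we can choose $\tau$ near $x$ in such a way that the branches have ideals
$$I_i=(\tau_{ij}:j\ne i),\qquad 1\le i\le l.$$
Locally $\sA_g^P$ is then the product of $(\sA_1^P)^l\times\sA_{g-l}^P$ and a polydisc whose co-ordinates are the $\tau_{ij}$ with $i\le l$, $i<j$.

The symbolic powers $I^{(n)}=\bigcap_iI_i^n$ of the ideal of $\Pi$ are generated by monomials in these co-ordinates, so they form a finitely generated normal algebra. Put
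$$\widetilde\sA_g=\Proj\bigoplus_nI^{(n)}\longrightarrow\sA_g^P,$$
and define $E$ by $\sO(-nE)=I^{(n)}\sO_{\widetilde\sA_g}$ for sufficiently divisible $n$. If $C\not\subset\Pi$, let $e$ be the degree of $E$ on the lift of $C$. By linear programming duality $e=\sum_pe_p$, where
\begin{equation}\label{e}
e_p=\max\Big\{\sum c_i:\ c_i\ge0,\ \ c_i=0\text{ for }i>l,\ \ c_i+c_j\le\ord_p\tau_{ij}\text{ for }i\le l,\ j\ne i\Big\}.
\end{equation}
At each $p$ we fix numbers $c_i$ that achieve this maximum, and call them the \emph{weights} of the branches. Like $\lambda$ and $\delta$, the number $e$ is additive on products and is multiplied by the degree under base change. We pass to finite covers of $C$ freely; in particular the $c_i$ can be taken to be integers.

\begin{lemma}\label{auto}
A section $F$ of $kM-bD$ with $k<12b$ lies in $I^{(12b-k)}$. If $F$ does not vanish identically on $C$, then $12\lambda-\delta\ge(12-k/b)(\lambda+e)$.
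\end{lemma}
\begin{proof}
Suppose that $F$ vanishes to order $n$ along $\Pi$. As a function of $\tau_{11}$, its leading normal term is a non-zero vector of elliptic modular forms of weight $k+n$ that vanish to order $b$ at the cusp. So $k+n\ge12b$. Hence $k\lambda-b\delta-(12b-k)e\ge0$.
\end{proof}

\section{The singularities of theta divisors}

In this section $(A,\Theta)$ is an indecomposable principally polarized abelian $g$-fold, $g\ge2$, and $\Theta=\{\theta=0\}$ is symmetric. Then $\Theta$ is normal with rational singularities \cite{EL}, and its Gauss map $\gamma$ is dominant. Put $\Theta_p=\Theta-p$. The \emph{minimal class} of dimension $d$ is $[\Theta]^{g-d}/(g-d)!$.

Call a non-empty closed subscheme $Y\subsetneq A$ \emph{special} if $H^i(I_Y(2\Theta)\otimes\alpha)=0$ for all $i>0$ and all $\alpha\in\Pic^0A$.

\begin{lemma}\label{trick}
If $Y$ is special and $Y\not\subset\Theta_p$, then $H^*(I_Y(\Theta_p))=0$. In particular $Y$ is connected, and if it is finite then it is a reduced point.
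\end{lemma}
\begin{proof}
Put $L=\sO(\Theta_p)$, $F=L|_Y$ and $G=I_Y\otimes L$, and let $r:L\to F$ be restriction. Write $*$ for derived convolution and $\sigma$ for the exchange of factors. Since $Y$ is special, $G*L$ is a vector bundle in degree $0$. Since second order theta functions are even, $\sigma$ acts trivially on $L*L$.

Hence the two maps $1*r$ and $\sigma\circ(1*r)$ from $F*L$ to $F*F$ agree after composition with $r*1:L*L\to F*L$. Their difference factors through a map $(G*L)[1]\to F*F$, which is zero because $F*F$ lies in degrees $\ge0$. Now take cohomology. If $s\ne0$ is the restriction to $Y$ of the section of $L$, we get $v\otimes s=s\otimes v$ for all $v\in H^*(F)$. So $H^*(F)=\C s$. Everything follows from this, by taking $p$ general for the last two statements.
\end{proof}

Put $V=V(Y)=\{p:Y\subset\Theta_p\}$ and $c=\codim V$. By the lemma, the Fourier--Mukai transform of $I_Y(\Theta)$ is supported on $V$. So $V\ne\emptyset$, and in cohomology
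\begin{equation}\label{chern}
\ch_{g-i}(I_Y(\Theta))=0\quad\text{for }i<c.
\end{equation}

\begin{lemma}\label{minimal}
Suppose that $Y$ is special and integral, of dimension $d$ with $1\le d\le g-2$. Then $c=d+1$, $Y$ has minimal class, and $Y+V_1=\Theta$ for every component $V_1$ of $V$ of codimension $c$.
\end{lemma}
\begin{proof}
Put $Z=Y+V_1\subset\Theta$. Let $K$ be the identity component of its stabilizer, $q:A\to A/K$ the quotient map and $\bar d=\dim q(Y)<\dim A/K$. Then $V_1$ is $K$-invariant, and $\dim q(Z)=\bar d+\dim q(V_1)$ by \cite[Theorem 8.1]{D2}. So $\codim Z=c-\bar d$.

Let $N$ be the pull-back of an ample bundle on $A/K$. The polynomial $\chi(\sO_Y(\Theta+tN))$ has degree at most $\bar d$, so the coefficient of $t^{\bar d+1}$ in $\chi(I_Y(\Theta+tN))$ is positive. By (\ref{chern}), $c\le\bar d+1$. Therefore $Z=\Theta$, $K=0$ and $c=d+1$. The case $i=d$ of (\ref{chern}) gives the class of $Y$.
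\end{proof}

Since $H^i(I_Y(\Theta_p))=0$ for $i>d+1$, it follows that $I_Y(\Theta)$ satisfies generic vanishing. As $Y$ has minimal class it is geometrically non-degenerate, and the results of \cite[\S\S4--5]{PP} apply. They say that $Y$ is Cohen--Macaulay, that the scheme $V$ is of pure dimension $g-1-d$ and of minimal class, and that
\begin{equation}\label{tor}
H^i(I_Y(\Theta_p))^\vee\cong\operatorname{Tor}_i(\sO_V,\C(p)).
\end{equation}

\begin{lemma}\label{hyper}
Suppose further that $Y=-Y$ and that $Y$ is normal outside a finite set. Then $(A,\Theta)$ is a hyperelliptic Jacobian.
\end{lemma}
\begin{proof}
It is enough to write $\Theta$ as the sum of a curve and a subvariety of codimension $2$. For then $A$ is a Jacobian \cite{S}, and $Y$, being of minimal class, is a translate of $\pm W_d$ \cite{D1}. The symmetry of $Y$ gives a $g^d_{2d}$ on the curve, and Clifford's theorem applies. So we can assume that $d\ge2$. Then $Y$ is normal, since it is Cohen--Macaulay.

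\emph{Traces} (after Ran \cite{R}). Addition $Y\times V\to\Theta$ has degree $N=\binom{g-1}d$, counted with the multiplicities of $V$. For general $z\in\Theta$, list the decompositions $z=y_j+v_j$, with multiplicities $m_j$. Then $T_z\Theta=T_{y_j}Y\oplus T_{v_j}V$; let $\pi_j$ be the projector onto the first summand.

Let $\omega$ be a holomorphic $d$-form on an equivariant resolution $\widetilde Y$ of $Y$. Its trace $\sum m_j\,\omega(y_j)\circ\Lambda^d\pi_j$ is a holomorphic form on a resolution of $\Theta$. It comes from $A$, since $H^d(\sO_\Theta)=H^d(\sO_A)$ and $\Theta$ has rational singularities. If $\omega$ itself comes from $A$, then the trace is determined by its integrals against invariant forms, and these depend only on the classes of $Y$ and $V$. Computing them with sums of co-ordinate subspaces in place of $Y$, $V$ and $\Theta$ shows that the trace is $\omega$. That is,
$$\sum m_j\Lambda^d\pi_j=1\quad\text{on }\Lambda^dT_z\Theta.$$
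This space has dimension $N=\sum m_j$ and each $\Lambda^d\pi_j$ has rank $1$. So all $m_j=1$, and the lines $\Lambda^dT_{y_j}Y$ and $\Lambda^{g-1-d}T_{v_j}V$ give dual bases.

It follows that the trace is injective, so that every $d$-form on $\widetilde Y$ comes from $A$. If a $1$-form on $\widetilde Y$ is invariant under $-1$, then its product with any $(d-1)$-form from $A$ has the wrong sign, and so vanishes. Hence $-1$ acts as $-1$ on $\Pic^0\widetilde Y$.

\emph{Gauss maps.} Let $p$ be general in a component $V_1$ of $V$. The first derivatives of $\theta(z+p)$ give $d+1$ independent sections of $\sO_Y(\Theta_p)$, which define the map
$$a_p:y\longmapsto\gamma(y+p)=T_yY+T_pV.$$
By (\ref{tor}), $h^0(\sO_Y(\Theta_p))=d+1$. So the moving part of this linear system is complete on $\widetilde Y$. It is invariant under $-1$, because $T_{-y}Y=T_yY$, and so its class does not vary with $p$. Thus $a_p$ is independent of $p$ up to projectivities. For general $y$ the space $T_yY$ is the intersection of the hyperplanes $\gamma(y+p)$, $p\in V_1$. We conclude that $a_p(y)=a_p(y')$ implies $T_yY=T_{y'}Y$, whenever $p$, $y$ and $y'$ are each general.

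Now fix a general hyperplane $\xi$ and a point $z=y_j+v_j$ of $\gamma^{-1}(\xi)$. Suppose that $T_{y'}Y\subset\xi$. By duality of the bases, $T_{y'}Y$ is transverse to some $T_{v_j}V$. Then $\Theta$, being normal, is smooth at $y'+v_j$, with tangent space $\xi$. So $T_{y'}Y=T_{y_j}Y$. Using the dual bases again, we see that all points of $\gamma^{-1}(\xi)$ have the same set of projectors $\pi_j$.

\emph{Commutation.} Regard $z$, $y_j$ and $v_j$ locally as functions of a covector $\xi$. Each is the gradient of its pairing with $\xi$, so has a symmetric derivative. Thus $dz=H\,d\xi$, where $H$ is a symmetric and non-degenerate tensor in $\Sym^2T_z\Theta$, and every $\pi_jH$ is symmetric. The point $-y_i+v_i$ also lies in $\gamma^{-1}(\xi)$, and its derivative is $(1-2\pi_i)H$. So $\pi_j(1-2\pi_i)H$ is symmetric too, which means that $\pi_i\pi_j=\pi_j\pi_i$.

The $\pi_j$ are therefore all the co-ordinate projectors of rank $d$ for some basis. Let $\epsilon$ be the projector onto the first basis vector and $J=\{j:\pi_j\epsilon=\epsilon\}$. Then $\sum_J\pi_j=\binom{g-3}{d-2}+\binom{g-3}{d-1}\epsilon$. Define a branch $w(\xi)$ of an algebraic function by
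$$\binom{g-3}{d-1}w=\sum_Jy_j-\binom{g-3}{d-2}z.$$
Since $dw=\epsilon\,dz$, the point $w$ traces out a curve and $z-w$ a variety of dimension $g-2$. Their sum is $\Theta$.
\end{proof}

\begin{proposition}\label{crux}
Suppose that $(A,\Theta)$ is not a hyperelliptic Jacobian. Let $\partial\ne0$ be an invariant vector field and put $\fa=(\theta^2,\theta\,\partial\theta)$. Then there is a point $x$ such that $\sJ(\fa^c)\supset\fm_x$ for all $c<1$.
\end{proposition}
\begin{proof}
The sheaf $(\theta,\partial\theta)\otimes\sO(\Theta)$ is a quotient of an extension of $\sO$ by $\sO$. So, on a log resolution where $\fa$ becomes $\sO(-F)$, the class $2\Theta-F$ is nef. By Nadel vanishing, $\sJ(\fa^c)$ is trivial or defines a special subscheme when $c<1$. The same holds after multiplying $\fa^c$ by a small power of any non-zero ideal. This subscheme lies in $\{\theta=\partial\theta=0\}$, which has codimension $2$. If it is finite for all $c<1$, then Lemma \ref{trick} finishes the proof.

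Otherwise let $c<1$ be least such that it is infinite. The pair $(A,\fa^c)$ is log canonical outside at most one point $x$. Choose $Y$ minimal among its log canonical centres of positive dimension. Then $Y$ is normal outside a finite set \cite{K}, and $-Y$ is also a centre.

Let $W$ be $Y$ or $Y\cup-Y$, and take $0<\varepsilon\ll\varepsilon'\ll1$. We claim that the ideal $\sJ=\sJ(\fa^{c-\varepsilon}I_W^{\varepsilon'})$ equals $I_W$. This is clear away from $x$. If $x$ exists, then it lies in $W$, since special subschemes are connected. Comparing discrepancies gives
$$I_W\supset\sJ\supset I_W\cap\sJ(\fa^{c-\varepsilon}\fm_x^{\varepsilon'}),$$
and the last multiplier ideal is $\fm_x$ by Lemma \ref{trick}. This proves the claim.

So $Y$ and $Y\cup-Y$ are both special. Since $V(Y\cup-Y)\subset V(Y)$, Lemma \ref{minimal} and (\ref{chern}) show that both have minimal class. Hence $Y=-Y$, and Lemma \ref{hyper} gives a contradiction.
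\end{proof}

Choose linear co-ordinates $z_i$ on $A$ and give them weights $\mu_1\ge\dots\ge\mu_g>0$. For a subvariety $Z$, let $w(Z)$ be the least weight of a monomial in the Taylor series of $\theta$ at a general point of $Z$. Say that $I\subset\{1,\dots,g\}$ is \emph{transverse} to $Z$ if $|I|=\codim Z$ and $\bigwedge_{i\notin I}dz_i$ is non-zero on $Z$. Put $\mu_I=\sum_{i\in I}\mu_i$.

\begin{corollary}\label{weights}
Suppose that $(A,\Theta)$ is not a hyperelliptic Jacobian and that $I$ is transverse to $Z$. Then $2w(Z)\le\mu_I+\mu_g$ if $\dim Z>0$, and $2w(Z)\le\mu_I+2\mu_g$ if $\dim Z=0$.
\end{corollary}
\begin{proof}
Take $\partial=\partial/\partial z_g$, so that $\fa$ has weighted order at least $2w(Z)-\mu_g$ along $Z$. If $\dim Z>0$, then $|\fa|^{-2c}$ is integrable near a general point of $Z$ for all $c<1$. So it is integrable on almost every slice with co-ordinates $(z_i)_{i\in I}$, which gives $c(2w(Z)-\mu_g)<\mu_I$. If $Z$ is a point, centre the co-ordinates there and use the integrability of $|z_g|^2|\fa|^{-2c}$.
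\end{proof}

\section{The slope inequality}

Put $\rho_2=2$, $\rho_3=8/3$, $\rho_4=5/2$, and $\rho_g=3(g-1)/(g+1)$ for $g\ge5$.

\begin{theorem}\label{slope}
Suppose that $g\ge2$ and that the generic point of $C$ gives an indecomposable principally polarized abelian variety $A$. Then
$$12\lambda-\delta\ge\rho_g(\lambda+e).$$
If $A$ is only assumed to have no principally polarized elliptic factor, then $10\lambda\ge\delta+2e$.
\end{theorem}

The second statement follows from the first by additivity. It is an equality when $g=2$, and there are non-constant families of genus $2$ with $e=0$.

\begin{proof}
We can assume that $\lambda>0$, since otherwise the family is isotrivial.

We begin with the cases that theta constants can handle. Let $S$ be the set of even characteristics whose theta constants do not vanish at $A$. At each cusp of level $2$, exactly $2^{2g-2}$ of the even theta constants vanish, to order $1/8$. Suppose that at every cusp these make up a proportion at least $f$ of $S$. Then the product over $S$ has slope at most $4/f$. So does some elementary symmetric function of the conjugates of its eighth power, which has level $1$ and does not vanish at $A$. Lemma \ref{auto} now gives the inequality with constant $12-4/f$.

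For a hyperelliptic Jacobian, $S$ is the set of partitions of the $2g+2$ branch points into halves. At the cusp given by a set of $2k$ branch points the proportion is $\frac12\big(1-\binom{g+1}k/\binom{2g+2}{2k}\big)$, which is at least $g/(2g+1)$. This recovers the slope $8+4/g$ of \cite{CH}, and $4-4/g\ge\rho_g$. If $g=3$ and $A$ is not hyperelliptic, then $f=4/9$. If $g=4$ and $A$ is not hyperelliptic, then $\Theta$ has isolated singularities \cite{B}. Each lowers the degree of the Gauss map from $24$ by at least $2$, so at most $11$ theta constants vanish and $f\ge53/125$. These values suffice.

From now on $g\ge5$ and $A$ is not hyperelliptic. We bound a height from above and from below, in the manner of \cite{CH} and \cite{X}.

Let $\E^+\supset\E|_C$ be the bundle generated at each $p$ by the forms $t^{-c_i}dz_i$. It is nef, because $\E$ is, and has degree $\lambda+e$. At $p$, translate by a $2$-torsion point so that $\theta$ has characteristic $(\frac12,\frac12)$ in each of the first $l$ variables. Write $a,b\in\Lie A$ in co-ordinates given by a local basis of $\E^+$. The Taylor coefficients in $(a,b)$ of
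\begin{equation}\label{cubic}
\theta(z+a)\,\theta(z+b)\,\theta(z-a-b)\big/\theta(z)^3
\end{equation}
span a lattice in $H^0(A,\sO(3\Theta))$. At almost all $p$ it is the obvious one, so these lattices define a vector bundle $W$ on $C$. Close up $A$ in $\PP(W)$ and put $H=\frac13\sO(1)$. For a cycle $Z$ of dimension $n$ on $A$ with closure $\overline Z$, put $h(Z)=H^{n+1}.\overline Z$.

\begin{lemma}\label{upper}
$h(A)\le(g+1)!\,(\lambda/2-\delta/12-e/2)$.
\end{lemma}
\begin{proof}
For $k=3n$ let $W_k$ be the image of $\Sym^nW$ in $H^0(A,\sO(k\Theta))$. Then $h(A)=\lim(g+1)!\,k^{-g-1}\deg W_k$.

Let $\theta_m$, $m\in(\Z/k)^g$, be the standard basis of theta functions of order $k$. For the norm $\|f\theta^k\|_{L^2}/\|\theta\|_{L^2}^k$, the functions $f=\theta_m/\theta^k$ are orthogonal, and their squared norm is a constant times $(\det\operatorname{Im}\tau)^{(k-1)/2}$. Comparing with the Hodge metric gives
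$$\deg W_k=k^g(k-1)\lambda/2-\sum_po_p,$$
where $o_p\in\Q$ is the order of the determinant of a local basis of $W_k$ with respect to these functions. We must show that $o_p\ge k^{g+1}(\delta_p/12+e_p/2)-O(k^g)$.

Local sections of $\theta^kW_k$ are combinations of Taylor coefficients of
$$\prod_{\nu=1}^k\theta(z+a_\nu)=\sum_mC_m(\tau,a)\,\theta_m(z),\qquad\sum a_\nu=0.$$
Here
$$C_m=\sum\exp\Big(\pi i\sum_\nu\tau[n_\nu-m/k]+2\pi i\sum_\nu(n_\nu-m/k)\cdot a_\nu\Big),$$
where the outer sum is over $n_\nu\in\Z^g$ with $\sum n_\nu=m$. If $k$ integers have mean $y$, then their variance is at least $\{y\}(1-\{y\})$. Write $Q=\sum a_vv^2$ as in (\ref{delta}). Every Taylor coefficient of $C_m$ then has order at least $\frac k2\sum_va_v\{v\cdot m/k\}(1-\{v\cdot m/k\})$. The sum of this over $m$ is $k^{g+1}(1-k^{-2})\delta_p/12$.

To bring in $e_p$, let $\tau^0$ be the block diagonal matrix obtained from $\tau$ by deleting the entries $\tau_{ij}$ with $i\le l$, $j\ne i$. The heat equation gives
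$$C(\tau,a)=\exp\Big(\sum\tau_{ij}D_{ij}\Big)\,C(\tau^0,a),$$
where the constant coefficient operator $D_{ij}$ has order one in the $i$th components of the $a_\nu$ and order one in their $j$th components. The vector $C(\tau^0,a)$ is a tensor product $C^{(1)}\otimes\dots\otimes C^{(l)}\otimes C'$ over the blocks. The Taylor coefficients of the factors span lattices $L_1,\dots,L_l,L'$, and the estimate above applies to each of them.

A coefficient of degree $n$ in $\prod_\nu\theta_{11}(z+a_\nu)$ vanishes at $z=0$ to order at least $k-n$. Such theta functions form a space of dimension at most $\max(n,1)$. So $L_i$ has a basis $b_1,\dots,b_k$ such that, for $n\ge2$, the coefficient of $b_n$ in $C^{(i)}$ vanishes to order at least $n$ in $a$. Passing to co-ordinates from $\E^+$ multiplies the $i$th components of the $a_\nu$ by $t^{c_i}$. Since $\ord\tau_{ij}\ge c_i+c_j$, the operators $\tau_{ij}D_{ij}$ are still integral in the new co-ordinates. Hence $\theta^kW_k$ lies in
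$$\bigotimes_{i\le l}\big\langle b_1,\ t^{2c_i}b_2,\ \dots,\ t^{kc_i}b_k\big\rangle\otimes L'.$$
This adds at least $k^{g+1}\sum c_i/2$ to the estimate for $o_p$.
\end{proof}

\begin{lemma}\label{lower}
$h(A)\ge-g!\,(g+3)(\lambda+e)/4$.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$. On a finite cover of $C$, the Harder--Narasimhan filtration of $\E^+$ can be refined to a complete flag whose quotients have degrees as close as we like, relative to the degree of the cover, to the Harder--Narasimhan slopes. (Apply repeatedly the fact that a bundle has, on some cover, a quotient line bundle of degree nearly its least slope.) So we can take a flag with successive quotients $\ell_1,\dots,\ell_g$, and real numbers $\mu_1>\dots>\mu_g>0$, independent over $\Q$, such that
$$\deg\ell_i\le\mu_i,\qquad|\mu|:=\sum\mu_i\le(1+\varepsilon)(\lambda+e).$$
Use co-ordinates adapted to the flag, with these weights.

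Let $Z\subset A$ be a subvariety over $\C(C)$, and let $a^\alpha$ be the monomial of least weight in the expansion of $\theta(z+a)$ along $Z$. Its coefficient is a well-defined non-zero section $s_Z$ of $\sO_Z(\Theta)\otimes\bigotimes\ell_i^{\alpha_i}$. Locally on $C$, the cube of $s_Z$ is given up to sign by the coefficient of $a^{2\alpha}b^\alpha$ in (\ref{cubic}). So $s_Z^3$ is a regular section of $\sO(1)\otimes\bigotimes\ell_i^{3\alpha_i}$ on $\overline Z$. Since $H$ is relatively ample,
$$h(Z)+w(Z)\deg Z\ge h(\operatorname{div}s_Z),$$
where $\deg$ means degree with respect to $\Theta$, and the right side is $0$ if $Z$ is a point.

Start with $Z_0=A$ and obtain $Z_{j+1}$ from $Z_j$ by replacing each component $Z$ by $\operatorname{div}s_Z$. Then $Z_j$ is an effective cycle of class $[\Theta]^j$. Let $w_j$ be the mean of $w$ over its components, weighted by degree. We have $w_0=0$ and $h(A)\ge-g!\sum_{j=1}^gw_j$.

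To bound $w_j$, work on a general fibre, with orthonormal co-ordinates adapted to the flag. For $Z$ of codimension $j$ and $|I|=j$, put
$$p_I(Z)=\int_Z\bigwedge_{i\notin I}\tfrac{\sqrt{-1}}2\,dz_i\wedge d\bar z_i\ \ge0.$$
This is positive only if $I$ is transverse to $Z$, and $\deg Z=(g-j)!\sum_Ip_I(Z)$. Since $Z_j$ has class $[\Theta]^j$, the number $p_I(Z_j)$ is independent of $I$. So we may average the bounds of Corollary \ref{weights} uniformly over $I$, which replaces $\mu_I$ by $j|\mu|/g$:
$$2w_j\le j|\mu|/g+\mu_g\quad(j<g),\qquad2w_g\le|\mu|+2\mu_g.$$
We can do better for $j\le2$. First, $w_1\le\mu_g$, since $\partial\theta/\partial z_g$ is non-zero on $\Theta$. Next, $\Theta$ is smooth at the general point of a component $Z$ of $Z_2$. If $I$ is transverse to $Z$, then $\partial\theta/\partial z_i\ne0$ there for some $i\in I$. So $w(Z)\le\mu_I-\mu_g$, and $w_2\le2|\mu|/g-\mu_g$. Adding up, and using $\mu_g\le|\mu|/g$, we get
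$$\sum w_j\le\Big(\frac{g+1}4+\frac1{2g}\Big)|\mu|+\frac{g-1}2\,\mu_g\le\frac{g+3}4\,|\mu|.$$
Let $\varepsilon\to0$.
\end{proof}

The two lemmas give $6\lambda-\delta-6e\ge-3\frac{g+3}{g+1}(\lambda+e)$, and the theorem is proved.
\end{proof}

\section{Curves in the boundary}

Put $\mu=0.505$ and $\rho=2\mu$. All that matters later is that $\rho>1$. We need a fact about lattices.

\begin{lemma}\label{core}
Let $T$ be an admissible form on a lattice $X$ of rank at most $9$, and let $\Lambda$ be a proper subgroup of $X^\vee$. Then $T\ge\sum\mu_\ell\ell^2$ for finitely many $\ell\in X^\vee-\Lambda$ and numbers $\mu_\ell>0$ with $\sum\mu_\ell=\mu$.
\end{lemma}
\begin{proof}
By convex duality it is enough to show that $m:=\langle T,Q\rangle\ge0.509$ for every positive definite form $Q$ on $X^\vee$ that is at least $1$ outside $\Lambda$. Take a Korkine--Zolotarev basis for $Q$, numbered backwards, with squared Gram--Schmidt lengths $\beta_k$. Thus $\beta_k$ is the minimum of a quotient lattice of rank $k$. Some basis vector lies outside $\Lambda$, so $1\le\beta_j+\frac14\sum_{k>j}\beta_k$ for some $j$.

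The dual of the quotient of rank $k$ is a sublattice of $X$. The inequality of the means gives $m\ge k\beta_k/\gamma_k^2$, where $\gamma_k$ is Hermite's constant. The known values of $\gamma_k$ for $k\le8$ \cite{CS}, with Mordell's bound $\gamma_9\le\gamma_8^{8/7}$, give $\beta_1\le m$, $\beta_2\le2m/3$ and $\beta_k\le0.55m$ for $3\le k\le9$.

Moreover $m\ge\beta_1t_1+\beta_2t_2$, where $t_1,t_2$ are the squared Gram--Schmidt lengths for $T$ on the sublattice of rank $2$. Here $t_1\ge1$, $t_1t_2\ge3/4$ and $\beta_2\le4\beta_1/3$. Taking the cases $t_1\le3$ and $t_1>3$ separately, we find $\beta_1+\beta_2/4\le m$. So $1\le(1+7\cdot0.55/4)\,m$ for any $j$, which is enough.
\end{proof}

\begin{proposition}\label{boundary}
If $2\le g\le10$ and $C\not\subset\Pi$, then $12\lambda-\delta\ge\rho(\lambda+e)$.
\end{proposition}
\begin{proof}
By Theorem \ref{slope} we can assume that $C\subset D$. The plan is to construct a good admissible form at each point of $C$ from the Fourier exponents of Jacobi forms.

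\emph{The data.} Let $\sigma$ be the cone of the stratum that contains the generic point of $C$. It is generated by squares of vectors that span a primitive sublattice $X$ over $\Q$. Call such a vector $x_j$ \emph{free} if some $\ell_j\in X^\vee$ is $1$ on $x_j$ and $0$ on the others. Then $X=X_0\oplus\bigoplus\Z x_j$. Fix an admissible form $T=T_0+\sum\ell_j^2$, with $T_0$ a form on $X_0$, that is $1$ on all the generators.

The abelian part is a product $B=\prod B_\beta$ of indecomposable factors, of dimensions $h_\beta$ and Hodge degrees $\lambda_\beta$. Each $\ell\in X^\vee$ gives a point $z_\ell=(z_{\ell\beta})$ of $B$. The toric block of $\tau$ is defined only modulo the span of $\sigma$, and we choose a rational lift of it. At each $p$ the logarithmic part $Q_p$ of $\tau$ is then defined on $X\oplus\bigoplus Y_\beta$, where $Y_\beta=\Z^{h_\beta}$, and has no entries between distinct $Y_\beta$. Formula (\ref{delta}) becomes
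\begin{equation}\label{bdelta}
\delta=\sum_p\min_{T'}\langle T',Q_p\rangle,
\end{equation}
where $T'$ runs over the admissible forms that are $1$ on the generators of $\sigma$.

Let $n_\beta(T)$ be the degree on $C$ of the bundle of Jacobi forms on $B_\beta$ of weight $0$ and index $T$, extended over the cusps by means of the chosen co-ordinates. It is linear in $T$. The monomial $\exp2\pi i\langle T,\tau\rangle$ is a rational section of the inverse of the product of these bundles, so that
\begin{equation}\label{sum}
\sum_p\langle T,Q_p\rangle+\sum_\beta n_\beta(T)=0.
\end{equation}

A branch of $\Pi$ at $p$ either belongs to a free vector, or is an elliptic factor $B_\beta$, or is a branch for a factor with $h_\beta\ge2$. Indeed, if its sublattice does not contain a generator of $\sigma$, then it is orthogonal to $X$ and descends to the limit of $B$. We have to account for the weights of all three kinds.

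\emph{Free vectors with $z_{\ell_j}=0$.} For these, take co-ordinates in which $z_{\ell_j}$ is identically zero. Then $q_{j\ell}=\exp2\pi i\tau(\ell_j,\ell)$ is a rational function on $C$ for each $\ell$. Among these indices, join $j$ to $k$ if $q_{j\ell_k}\ne1$, and choose a maximal matching in the resulting graph.

For a matched pair put $q=q_{j\ell_k}$. The function $(q-1)^2/q$ has order at least $-|\ord_pq|+2(c_j+c_k)$ at $p$, and these orders sum to zero. Define $T_p$ by adding $\pm\mu\ell_j\ell_k$ to $T$ for each matched pair, with sign opposite to that of $\ord_pq$. Then $T_p$ is admissible, it is $1$ on the generators, and
\begin{equation}\label{matched}
0\ge\sum_p\langle T_p-T,Q_p\rangle+\rho\sum_p\sum_{j\ \rm matched}c_j.
\end{equation}

We move each unmatched $\Z x_j$ out of $X$ and regard it as a further $Y_\beta$, with co-ordinate $y=\ell_j$ and with $\lambda_\beta=n_\beta=0$. From now on $T$ and $T_p$ denote the restrictions to what is left of $X$. Equations (\ref{sum}) and (\ref{matched}) are unaffected. As the matching is maximal, $Q_p$ still has no entries between distinct $Y_\beta$.

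\emph{Claim.} For each $\beta$ and $p$ there is a form $T_{\beta p}(x,y)$ on $X\oplus Y_\beta$, with $T_{\beta p}(x,0)=T_p(x)$, that has the following properties.

(1) If $y\ne0$ is integral, then $T_{\beta p}(x,y)\ge1$ for integral $x$, and $T_{\beta p}(x,y)\ge1/2$ for real $x$. If $Y_\beta=\Z x_j$, then $T_{\beta p}(0,1)=1$.

(2) $n_\beta(T)+(12-\rho)\lambda_\beta\ge\sum_p\langle T_{\beta p}-T_p,Q_p\rangle+\rho\,c(\beta)$. Here $c(\beta)$ is the total weight, over all $p$, of the branches that lie in the factor $\beta$ and of the free vectors $x_j$ with $z_{\ell_j\beta}\ne0$.

Grant this for the moment. Complete the square to write $T_{\beta p}=T_p(x+R_\beta y)+N_\beta(y)$, where $N_\beta\ge1/2$ on non-zero vectors, and put
$$T_p'=T_p\Big(x+\sum R_\beta y_\beta\Big)+\sum N_\beta(y_\beta).$$
By (1), $T_p'$ is admissible and is $1$ on the generators of $\sigma$. Also $\langle T_p'-T_p,Q_p\rangle=\sum_\beta\langle T_{\beta p}-T_p,Q_p\rangle$. Every weight occurs in (\ref{matched}) or in some $c(\beta)$. So (\ref{bdelta}), (\ref{sum}), (\ref{matched}) and (2) give $\delta\le(12-\rho)\lambda-\rho e$, as required.

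\emph{Proof of the claim for $Y_\beta=\Z x_j$.} Since $C\not\subset\Pi$, some $q_{j\ell}$ with $\ell\in X^\vee$ is not $1$. If this holds for a free $\ell_k$, take $\ell=\ell_k$ and $\mu_\ell=\mu$. Otherwise apply Lemma \ref{core} to $T_0$. In either case $T_p\ge\sum\mu_\ell\ell^2$, where $\sum\mu_\ell=\mu$ and all $q_{j\ell}\ne1$. Put
$$T_{\beta p}=\Big(T_p-\sum\mu_\ell\ell^2\Big)(x)+\sum\mu_\ell\big(\ell(x)\pm y/2\big)^2+(1-\mu/4)y^2,$$
with signs opposite to those of $\ord_pq_{j\ell}$. Then (1) is clear. Property (2) follows, as in (\ref{matched}), from the functions $(q_{j\ell}-1)^2/q_{j\ell}$ and $q_{j\ell_j}$.

\emph{Proof of the claim for $B_\beta$.} Put $h=h_\beta$. Give the coefficient $\mu_\ell=\mu$ to each free $\ell=\ell_j$ with $z_{\ell\beta}\ne0$. If $h=1$ and there is none, then $z_{\ell\beta}\ne0$ for some $\ell\in X_0^\vee$, because $C\not\subset\Pi$; in that case choose the $\ell$ and $\mu_\ell$ by Lemma \ref{core}. Put $\kappa=\sum\mu_\ell\le(10-h)\mu$ and $T_p^0=T_p-\sum\mu_\ell\ell^2\ge0$.

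For each chosen $\ell$ we take Jacobi forms $\phi$ of index $1$, and of weight $k$ say, that vanish doubly at $0$ and do not vanish at $z=z_{\ell\beta}$. Regard their Fourier exponents as quadratic forms $U(x,y)$ with $U(x,0)=x^2$. At $p$, for a suitable exponent $U$,
$$\ord_p\phi\ge\langle U-x^2,Q_p\rangle+2\ord_pz,\qquad x=\ell,$$
where $\ord_pz$ is the order of contact with the zero section. By (\ref{e}), $\ord_pz$ is at least the weight of $x_j$ if $\ell=\ell_j$, plus the weight of $B_\beta$ if $h=1$. We average over the following choices of $\phi$, and write $U_\ell$ for the averaged exponent at $p$.

(a) If $h\ge3$, take $k=2$ and
$$\phi=\theta[a](z)\,\theta[a](-z)\,\theta[b](0)^2-\theta[b](z)\,\theta[b](-z)\,\theta[a](0)^2,$$
with real characteristics $a,b$. This is non-zero for almost all $(a,b)$. Average over the real torus of pairs $(a,b)$, that is, take the limit over torsion points of large order. Let $a',b'$ be the upper halves of the characteristics and $\|\cdot\|$ the distance to $\Z$. Every exponent is at least $\|a'\cdot y\|^2+\|b'\cdot y\|^2$ for integral $x$, and at least the smaller of these two terms for real $x$. So, for $y\ne0$, we have $U_\ell\ge1/6$ for integral $x$ and $U_\ell\ge1/24$ for real $x$. Put $m=1-\kappa/6$.

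(b) If $h=2$, then $z$ lies on at most two of the six odd theta divisors. Take $k=1$ and average over the squares of four odd theta functions that do not vanish at $z$. For primitive $y$, four of the six odd characteristics have $a'\cdot y\notin\Z$. So $U_\ell\ge0$ always, and $U_\ell\ge1/8$ for integral $x$ and primitive $y$. Put $m=\max(\mu,1-\kappa/8)$.

(c) If $h=1$, take $k=1$ and $\phi=\theta_{11}(z)^2$. Then $U_\ell\ge0$ always, and $U_\ell\ge1/4$ for integral $x$ and $y=\pm1$. Put $m=\max(1/2,1-\kappa/4)$ and $\rho_1=0$.

In all cases
\begin{equation}\label{budget}
k\kappa+m(12-\rho_h)\le12-\rho,\qquad\text{and}\qquad m\rho_h\ge\rho\quad\text{if }h\ge2.
\end{equation}
In (a) the two conditions coincide, and $m\rho_h$ is at least $1.09$, $1.23$ and $1.15$ for $h=3$, $h=4$ and $h\ge5$ respectively. In (b) the left side of the first is at most $10$. In (c) it is at most $\max(6+9\mu,12-2\mu)$, since $\mu\le\kappa\le9\mu$.

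Let $N$ be an admissible form on $Y_\beta$ that computes $\delta_p$ for $B_\beta$. Let $R:Y_\beta\to X\otimes\mathbb R$ minimize $\langle T_p^0(x+Ry),Q_p\rangle$. It can be taken to have no components along the matched vectors. Define
$$T_{\beta p}=T_p^0(x+Ry)+\sum\mu_\ell U_\ell(\ell(x),y)+mN(y).$$
The bounds for $U_\ell$ give (1). Here we use $1-\kappa/8\ge1/2$ in (a), and $mN(y)\ge2$ for imprimitive $y$ in (b) and (c).

For (2), add three inequalities. The first is the non-negativity of the N\'eron--Tate height,
$$n_\beta\Big(T-\sum\mu_\ell\ell^2\Big)\ge\sum_p\big\langle T_p^0(x+Ry)-T_p^0(x),\,Q_p\big\rangle.$$
The second comes from $n_\beta(\ell^2)+k\lambda_\beta=\sum_p\ord_p\phi$, averaged over $\phi$ and summed with coefficients $\mu_\ell$. The third is $m$ times Theorem \ref{slope} for $B_\beta$, or $m$ times the equation $12\lambda=\delta$ if $h=1$. By (\ref{budget}) their sum implies (2).
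\end{proof}

\section{The canonical model}

Let $\widetilde A_g$ be the coarse space of $\widetilde\sA_g$, and put $L_s=(12-s)M-D-sE$.

\begin{proposition}\label{nef}
If $3\le g\le10$ and $0\le s\le\rho$, then $L_s$ is nef on $\widetilde A_g$. If $0<s<\rho$ and $L_s.C=0$, then $C$ lies over $(A_1^P)^k\times\{\text{point}\}$ for some $k\ge1$, and $E.C=-\lambda$.
\end{proposition}
\begin{proof}
Suppose that $k\ge0$ branches of $\Pi$ contain the generic point of the image of $C$. Then $C$ maps to $\Sigma=(\sA_1^P)^k\times\sA_{g-k}^P$, and its projection to the last factor does not lie in the locus of products there. Let $\lambda',\delta',e'$ be the invariants of this projection, all zero if $k=g$, and let $\lambda_1,\dots,\lambda_k$ be the other Hodge degrees. Then $\delta=\delta'+12\sum\lambda_i$. We claim that
\begin{equation}\label{normal}
E.C\le e'-\sum\lambda_i.
\end{equation}

Take $n$ sufficiently divisible. Along $C$, let $\mathfrak j$ be the ideal of $\Sigma$ and put $\mathfrak c=\bigcap_{i\le k}I_i^n$. The conormal bundle of $\Sigma$ is
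$$\bigoplus_{i<j\le k}\E_i\otimes\E_j\ \oplus\ \bigoplus_{i\le k}\E_i\otimes\E'.$$
At the generic point of $C$ the ideal $\mathfrak c$ generates $\sO(-nE)$. Choose $m$ maximal such that $\mathfrak c\cap\mathfrak j^m$ has non-zero image in $\sO(-nE)|_C$. We get a non-zero rational map from $(\mathfrak c\cap\mathfrak j^m)/(\mathfrak c\cap\mathfrak j^{m+1})$, pulled back to $C$, to $\sO(-nE)|_C$. The source is $\bigotimes\E_i^n$ tensored with a nef bundle. The map becomes regular at $p$ after multiplication by any section of the $n$th symbolic power of the ideal of the remaining branches, so it has a pole of order at most $ne_p'$. This proves (\ref{normal}).

Therefore $L_s.C\ge12\lambda'-\delta'-s(\lambda'+e')$, which is non-negative by Proposition \ref{boundary}. If $L_s.C=0$ and $0<s<\rho$, then $\lambda'=e'=\delta'=0$ and (\ref{normal}) is an equality. Since $aM-D$ is ample for $a>12$, the projection to the last factor is constant.
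\end{proof}

\begin{theorem}\label{canonical}
The class $11M-D-E$ is semi-ample on $\widetilde A_{10}$, and the morphism $\varphi$ that it defines maps $\widetilde A_{10}$ onto the canonical model $A_{10}^{\rm can}$.

(1) The curves contracted by $\varphi$ are those that lie over some $(A_1^P)^k\times\{\text{point}\}$ and have $E.C=-\lambda$. In particular $A_{10}^P-\Pi$ is an open subvariety of $A_{10}^{\rm can}$.

(2) $A_{10}^{\rm can}$ is the flip of $A_{10}^P$ along $\Pi$, and has terminal singularities.

(3) If $B$ is a principally polarized abelian $9$-fold with no principally polarized elliptic factor, then the curve $A_1^P\times\{B\}$ is replaced by $\PP(H^1(\sO_B))/\operatorname{Aut}(B,\Theta)$, which parametrizes the non-split extensions of $B$ by $\mathbb G_a$.
\end{theorem}
\begin{proof}
Since $A_{10}^P$ is terminal \cite{ASB} and its canonical class is $11M-D$, the canonical ring of $A_{10}$ is the ring of sections of $11M-D$. By Lemma \ref{auto}, in sufficiently divisible degrees this is the ring of sections of $L_1$. It is finitely generated \cite{BCHM}. The class $L_1$ is big, since $A_{10}$ is of general type \cite{T}, and it is nef by Proposition \ref{nef}. A nef and big class whose ring of sections is finitely generated is semi-ample \cite[Theorem 2.3.15]{L}. This gives $\varphi$.

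Proposition \ref{nef} shows that contracted curves are as in (1). Conversely such a curve has $\delta=12\lambda$ and $E.C=-\lambda$, so that $L_1.C=0$. None of them meets the complement of $E$, so $\varphi$ is an open embedding there.

The map from $A_{10}^P$ to its canonical model extracts no divisor, and by (1) it contracts none. Let $A_{10}^P\to B_{10}$ be the extremal contraction defined by $12M-D$, whose exceptional locus is $\Pi$ \cite{SB2}. Every curve contracted by $\varphi$ is trivial on $12M-D$, so there is a morphism $A_{10}^{\rm can}\to B_{10}$. It is small, and the canonical class is ample on its source. So it is the flip, and flips preserve terminal singularities.

Finally, along $\sA_1^P\times\{B\}$ there is just one branch of $\Pi$, with normal bundle $\E_1^\vee\otimes\Lie B$. The part of $\widetilde\sA_{10}$ above this curve is $\sA_1^P\times\PP(\Lie B)$, and by (1) the map $\varphi$ contracts exactly the first factor. The polarization identifies $\Lie B$ with $H^1(\sO_B)=\operatorname{Ext}^1(B,\mathbb G_a)$, which gives (3).
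\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[ASB]{ASB} J. Armstrong and N. I. Shepherd-Barron, \emph{The singularities of $A_g^P$}, arXiv:1604.05943.
\bibitem[B]{B} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Ch]{Ch} Y. Chen, \emph{Generic vanishing subschemes of codimension three}, arXiv:2609.15391.
\bibitem[CH]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup. 21 (1988).
\bibitem[CS]{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, Springer, 1999.
\bibitem[D1]{D1} O. Debarre, \emph{Minimal cohomology classes and Jacobians}, J. Algebraic Geom. 4 (1995).
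\bibitem[D2]{D2} O. Debarre, \emph{Complex tori and abelian varieties}, Amer. Math. Soc., 2005.
\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
\bibitem[G]{G} S. Grushevsky, \emph{Geometry of $\sA_g$ and its compactifications}, arXiv:0711.0094.
\bibitem[HH]{HH} B. Hassett and D. Hyeon, \emph{Log canonical models for the moduli space of curves: the first divisorial contraction}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem[HJ]{HJ} S. Huang and Z. Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.
\bibitem[HS]{HS} K. Hulek and G. K. Sankaran, \emph{The nef cone of toroidal compactifications of $\sA_4$}, Proc. London Math. Soc. 88 (2004).
\bibitem[K]{K} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. 308 (1997).
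\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem[MeP]{MeP} F. Meng and M. Popa, \emph{The generic vanishing conjecture and singularities of theta divisors}, arXiv:2611.24361.
\bibitem[MuP]{MuP} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).
\bibitem[PP]{PP} G. Pareschi and M. Popa, \emph{Generic vanishing and minimal cohomology classes on abelian varieties}, Math. Ann. 340 (2008).
\bibitem[R]{R} Z. Ran, \emph{On subvarieties of abelian varieties}, Invent. Math. 62 (1981).
\bibitem[S]{S} S. Schreieder, \emph{Theta divisors with curve summands and the Schottky problem}, Math. Ann. 365 (2016).
\bibitem[SB1]{SB1} N. I. Shepherd-Barron, \emph{Perfect forms and the moduli space of abelian varieties}, Invent. Math. 163 (2006).
\bibitem[SB2]{SB2} N. I. Shepherd-Barron, \emph{An exceptional locus in the perfect compactification of $A_g$}, arXiv:1604.05954.
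\bibitem[SY]{SY} C. Schnell and R. Yang, \emph{Higher multiplier ideals}, arXiv:2309.16763.
\bibitem[T]{T} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).
\bibitem[Wa]{Wa} H. Wang, \emph{The Kodaira dimension and minimal models of $\sA_6$}, arXiv:2610.40136.
\bibitem[We]{We} R. Weissauer, \emph{Untervariet\"aten der Siegelschen Modulmannigfaltigkeiten von allgemeinem Typ}, Math. Ann. 275 (1986).
\bibitem[X]{X} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).
\end{thebibliography}
\end{document}
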